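# The optimal soundness of the AND test

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a Boolean function satisfies $f(x\wedge y)=f(x)\wedge f(y)$ with probability $1-\varepsilon$. We prove that it is $30\sqrt\varepsilon$-close to a constant or an AND. This is optimal up to the constant and holds under every product measure. It answers the first open question of Filmus, Lifshitz, Minzer and Mossel. We also determine the optimal exponent when $\wedge$ is replaced by any Boolean gate. Finally, we obtain linear and polynomial bounds in their structure theorems for the one-sided noise operator.

## 1. Introduction

Write $\mathrm{AND}_S(x)=\prod_{i\in S}x_i$, so that $\mathrm{AND}_\emptyset=1$. Let $\mathcal A$ consist of these functions and the zero function. The distance between two Boolean functions is the probability that they differ, and $\mu_p$ is the $p$-biased measure on $\{0,1\}^n$.

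### Previous results

Suppose $f(x\wedge y)\ne f(x)f(y)$ with probability $\varepsilon$ for uniform $x,y$, and let $\delta=\operatorname{dist}(f,\mathcal A)$.

- Nehama [N] proved $\delta=O((n\varepsilon)^{1/3})$.
- Filmus, Lifshitz, Minzer and Mossel [FLMM, Theorem 1.1] proved that $\delta\to0$ as $\varepsilon\to0$, uniformly in $n$. Their dependence is superpolynomial. Their best estimates, for $\mathbb Ef$ bounded below, require $\varepsilon=\exp(-\Theta(\log^2(1/\delta)))$.
- Chase, Filmus, Minzer, Mossel and Saurabh [CFMMS] extended the qualitative theorem to all gates, and answered the second and third open questions of [FLMM].
- Alekseev and Filmus [AF] extended it to all Boolean predicates, with tower-type bounds in general.

Open Question 1 of [FLMM] asks for the optimal dependence, and the authors conjecture that it is polynomial. The conjecture appears in a discussion of their Theorem 1.1, but as printed it refers to their one-sided Theorem 1.5. We prove both readings, with optimal exponents. To our knowledge, no dimension-free polynomial bound was known for either.

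### New results

**Theorem 1 (main theorem).** Let $\mu$ be any product measure on $\{0,1\}^n$ and let $F,f\colon\{0,1\}^n\to\{0,1\}$. For independent $x,y\sim\mu$, put
$$\varepsilon=\Pr[F(x\wedge y)\neq f(x)f(y)],\qquad \alpha=\mathbb E_\mu f,\qquad \delta=\operatorname{dist}_\mu(f,\mathcal A).$$
Then $\alpha\delta\le900\,\varepsilon$. Since $\delta\le\alpha$, it follows that
$$\delta\le30\sqrt\varepsilon .$$

For the uniform measure and $F=f$, Section 4 gives examples with $\varepsilon=\delta^2+o(1)$ for every $\delta\le1/2$. So the answer to Open Question 1 is $\delta=\Theta(\sqrt\varepsilon)$.

When $\alpha$ is bounded below, the bound is linear. In particular, $O(1/\delta)$ repetitions of the AND test suffice in the dictatorship tester proposed in [PRS].

The next result is a sharp form of [FLMM, Theorem 2.10].

**Theorem 2 (several functions).** Let $m\geq2$ and $\zeta>0$. Let $x^j\sim\mu_{p_j}$, $j\in[m]$, be independent, with $0<p_j\le1-\zeta$, and let $z=x^1\wedge\dots\wedge x^m$. Let $F,f_1,\dots,f_m$ be Boolean with $\alpha_j=\mathbb Ef_j(x^j)>0$. Put
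$$\varepsilon=\Pr\Big[F(z)\ne\prod_jf_j(x^j)\Big],\qquad \eta=\frac{\varepsilon}{\alpha_1\cdots\alpha_m}.$$
Then some $h\in\mathcal A$ satisfies $\Pr[f_j(x^j)\ne h(x^j)]\le C\eta\alpha_j$ for all $j$, and $\Pr[F(z)\neq h(z)]\le C\varepsilon$. Here $C=C(m,\zeta)$.

Now let $\varphi\colon\{0,1\}^m\to\{0,1\}$ depend on all of its $m\ge2$ variables. We apply it to vectors coordinatewise. Let $\mathcal P_\varphi$ be the set of Boolean $f$ for which some $F$ satisfies
$$F(\varphi(x^1,\dots,x^m))=\varphi(f(x^1),\dots,f(x^m))$$
identically. Such pairs $(F,f)$ are the *skew polymorphisms* of [CFMMS].

For $b\in\{0,1\}$, let $k_b$ be the least number of entries of $(b,\dots,b)$ that must be flipped to change the value of $\varphi$. Define
$$\kappa=\begin{cases}1&\text{if }\mathbb E\varphi=1/2,\\ \max(k_0,k_1)&\text{otherwise.}\end{cases}$$

**Theorem 3 (every gate).** If $f(\varphi(x^1,\dots,x^m))\ne\varphi(f(x^1),\dots,f(x^m))$ with probability $\varepsilon$ over uniform inputs, then $\operatorname{dist}(f,\mathcal P_\varphi)\le C_\varphi\,\varepsilon^{1/\kappa}$. For every $\varphi$, this is optimal up to the constant $C_\varphi$.

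The last two results concern the operator $Tf(x)=\mathbb E_{z\sim\mu_\rho}f(x\wedge z)$. In both, $f$ is $[0,1]$-valued, $g$ is Boolean, and the underlying measure is $\mu_p$. The parameters satisfy $p,\rho\in[\zeta,1-\zeta]$, $\lambda\in[\zeta,1]$ and $0<\eta\le1/2$. The constants $C,c>0$ depend only on $\zeta>0$.

**Theorem 4 (one-sided error).** If $\mathbb E[(1-g)Tf]\le\eta$ and $\Pr[g=1,\ Tf\le\lambda]\le\eta$, then $g$ is $C\eta$-close to a monotone Boolean function of at most $e^{C/\eta}$ variables.

The proof of [FLMM, Theorem 2.11] gives a doubly exponential dependence. The linear dependence is optimal: take $f=0$ and let $g$ indicate a random set of density about $\eta$.

**Theorem 5 (approximate eigenfunctions).** Let $\rho=1/2$ or $\rho\le1/2-\zeta$, and suppose $\|Tf-\lambda g\|_1\le\eta$. Then either $\mathbb E_{\mu_p}g$ and $\mathbb E_{\mu_{\rho p}}f$ are both at most $C\eta^c$, or there are $s\le C$ disjoint nonempty sets $S_1,\dots,S_s$ such that:

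1. Their union $I$ has size at most $C\log(1/\eta)$, and they are singletons if $\rho<1/2$.
2. $g$ is $C\eta^c$-close to $\bigwedge_t\bigvee_{i\in S_t}x_i$.
3. The $\mu_{\rho p}$-average $\tilde f$ of $f$ over the coordinates outside $I$ is within $C\eta^c$ of $\lambda\rho^{-s}\bigwedge_t\bigoplus_{i\in S_t}x_i$ at every point.

For accuracy $\delta$, [FLMM] requires $\eta=\exp(-\exp(\Theta(\log^2(1/\delta))))$ when $\rho=1/2$, and $\eta=\exp(-\Theta(\log^2(1/\delta)))$ when $\rho\le 1/2-\zeta$. We do not determine the optimal $c$.

**Idea of the main proof.** Exchanging $x_i$ with $y_i$ does not change $x\wedge y$. So the unit vector $f/\sqrt\alpha$ passes the quantum product test of Harrow and Montanaro [HM] with probability at least $1-\varepsilon/\alpha^2$. It is therefore close to a product function. We round that function to a subcube, and the subcube to an AND. Each step loses only a constant factor in the *relative* error, however small $\alpha$ is.

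### Standard facts

We use the biased Fourier basis $\chi_U$; see [OD, Chapters 8–10]. Write $D_ih(x)=h(x^{i\to1})-h(x^{i\to0})$, and write $E_J$ for conditional expectation given $x_J$. Unmarked norms are $L^2$ norms.

- **(F1)** If $(a_i,b_i)$ are i.i.d. pairs of nonconstant bits with correlation $\sigma$, then $\mathbb E[\chi_U(a)\mid b]=\sigma^{|U|}\chi_U(b)$. Each character is taken with its own bias.
- **(F2)** (Hypercontractivity.) For $p\in[\zeta,1-\zeta]$ there is $\Gamma=\Gamma(\zeta)\geq2$ with $\|h^{\le k}\|^2\le\Gamma^k\|h\|_{4/3}^2$. If $|h|\le1$, this is at most $\Gamma^k\Pr[h\ne0]^{3/2}$.
- **(F3)** (Poincaré.) $p(1-p)\sum_i\|D_ih\|^2=\sum_U|U|\hat h(U)^2\ge\operatorname{Var}h$.
- **(F4)** (Harris's inequality.) Under a product measure, decreasing events satisfy $\Pr[A\cap B]\ge\Pr[A]\Pr[B]$.

## 2. Proof of the main theorem

We use two elementary inequalities. For unit vectors $a,b$ and a subspace $V$,
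$$\operatorname{dist}(a,V)\le\sqrt{1-\langle a,b\rangle^2}+\operatorname{dist}(b,V).\tag{1}$$
This follows by first projecting $a$ onto $b$. For sets $A,B$ of positive measure and $0\le\theta<1$,
$$\mu(A\cap B)^2\ge(1-\theta)\mu(A)\mu(B)\quad\Longrightarrow\quad\mu(A\triangle B)\le\frac\theta{1-\theta}\,\mu(A).\tag{2}$$
This follows from $1+\mu(A\triangle B)/\mu(A\cap B)\le\mu(A)\mu(B)/\mu(A\cap B)^2$.

### 2.1 The product test

Let $\mathcal H=\mathcal H_1\otimes\dots\otimes\mathcal H_n$ be a tensor product of Euclidean spaces. On $\mathcal H\otimes\mathcal H$, let $\Pi_i$ be the average of the identity and the map exchanging the two copies of $\mathcal H_i$. Then $\Pi=\Pi_1\cdots\Pi_n$ is the orthogonal projection onto the vectors invariant under all $n$ exchanges.

For a unit vector $u\in\mathcal H$, let $\omega(u)$ be the maximum of $\langle u,v_1\otimes\dots\otimes v_n\rangle^2$ over unit vectors $v_i$.

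The next lemma is known. The first bound of this kind is in [HM], the inductive method is due to Soleimanifar and Wright [SW], and the exact tradeoff is in [BJW]. We include the proof.

**Lemma 6.** $\|\Pi(u\otimes u)\|^2\le(1+\omega(u))/2$.

*Proof.* For $n=1$ we have $\omega(u)=1$. For $n>1$, take a singular value decomposition $u=\sum_j\sqrt{\lambda_j}\,a_j\otimes u_j$. Here $\sum_j\lambda_j=1$, and the families $a_j\in\mathcal H_1$ and $u_j\in\mathcal H_2\otimes\dots\otimes\mathcal H_n$ are orthonormal. Testing $u$ against product vectors with first factor $a_j$ gives $\lambda_j\omega(u_j)\le\omega(u)$.

For $j<k$ put $a_{jk}=(a_j\otimes a_k+a_k\otimes a_j)/\sqrt2$, and define $u_{jk}$ in the same way. These are unit vectors. With $\Pi'=\Pi_2\cdots\Pi_n$,
$$\Pi(u\otimes u)=\sum_j\lambda_j\,(a_j\otimes a_j)\otimes\Pi'(u_j\otimes u_j)+\sum_{j<k}\sqrt{\lambda_j\lambda_k}\;a_{jk}\otimes\Pi'u_{jk}.$$
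The summands are orthogonal. By induction, the squared norm is at most
$$\sum_j\lambda_j^2\,\frac{1+\omega(u_j)}2+\sum_{j<k}\lambda_j\lambda_k=\frac12+\frac12\sum_j\lambda_j^2\,\omega(u_j)\le\frac{1+\omega(u)}2.\qquad\square$$

### 2.2 From a product function to a product set

Let $\mu=\bigotimes_i\mu_i$ be a finite product probability space, and let $\mathcal H_i=L^2(\mu_i)$. For a set $A$ of positive measure, write $u_A=1_A/\sqrt{\mu(A)}$.

**Lemma 7.** If $\omega(u_A)\ge1-\gamma$ with $\gamma\le1/90$, then some product set $B=\prod_iB_i$ satisfies $\langle u_A,u_B\rangle^2\ge1-54\gamma$.

*Proof.* We use the classical symmetrization argument for sums of independent random variables. Put $\psi(s)=\min\{1,(1-e^{-s})^2\}$. For real $s$ and $0\le t\le3$,
$$1-\cos ts\le9\psi(s),\qquad\qquad\psi(s)\le2\Big(1-\frac{\sin3s}{3s}\Big).\tag{3}$$

For the first inequality, concavity of $1-e^{-s}$ gives
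$$\psi(s)\ge(1-e^{-|s|})^2\ge(1-e^{-2/3})^2\min\{1,9s^2/4\}\ge\tfrac19\min\{2,9s^2/2\}.$$
For the second, if $|s|\ge\ln2$ then $|3s|>2$, so the right side is at least $1$. If $|s|\le\ln 2$, then $\psi(s)\le (s/\ln2)^2\le2.1s^2$, while the right side is at least $3s^2(1-9s^2/20)\ge2.3s^2$.

For any nonnegative unit vector $v\in L^2(\mu)$ and any $c>0$, optimizing pointwise gives
$$\min_{X}\|v-c1_X\|^2=\mathbb E_\mu\min\{v^2,(v-c)^2\}=\mathbb E_{v^2\mu}\,\psi(\ln v-\ln c).\tag{4}$$

Choose $v=\prod_iv_i(x_i)$ with $\|v_i\|=1$ and $\langle u_A,v\rangle^2\ge1-\gamma$. Replacing $v_i$ by $|v_i|$, we may assume $v_i\ge0$. From now on, expectations are under the product probability measure $v^2\mu$. Under this measure the variables $L_j=\ln v_j(x_j)$ are finite and independent.

For $c=\langle u_A,v\rangle/\sqrt{\mu(A)}$ we have $\|v-c1_A\|^2\le\gamma$. So (4) gives $\mathbb E\psi(\sum_jL_j-\ln c)\le\gamma$. Put $\xi_j(t)=\mathbb Ee^{\mathrm itL_j}$. By (3), for $0\le t\le3$,
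$$\prod_j|\xi_j(t)|\ge\mathbb E\cos\Big(t\Big(\sum_jL_j-\ln c\Big)\Big)\ge1-9\gamma.$$
If $L_j'$ is an independent copy of $L_j$, it follows that
$$\sum_j\mathbb E\big[1-\cos t(L_j-L_j')\big]=\sum_j\big(1-|\xi_j(t)|^2\big)\le-2\ln(1-9\gamma)\le20\gamma.$$

Averaging over $t\in[0,3]$ and using (3) gives $\sum_j\mathbb E\psi(L_j-L_j')\le40\gamma$. Hence there are numbers $\ell_j$ such that $\gamma_j=\mathbb E\psi(L_j-\ell_j)$ satisfy $\sum_j\gamma_j\le40\gamma<1$.

Applying (4) in coordinate $j$ gives a set $B_j$ with $\|v_j-e^{\ell_j}1_{B_j}\|^2=\gamma_j<1$. So $B_j$ has positive measure and $\langle v_j,u_{B_j}\rangle^2\ge1-\gamma_j$. Multiplying over $j$ gives $\langle v,u_B\rangle^2\ge1-40\gamma$. By (1),
$$1-\langle u_A,u_B\rangle^2\le(1+\sqrt{40})^2\gamma\le54\gamma.\qquad\square$$

### 2.3 Proof of Theorem 1

Deleting deterministic coordinates, we may assume that each $p_i=\Pr[x_i=1]$ lies in $(0,1)$. We may also assume $\alpha>0$. Put $A=f^{-1}(1)$ and $\eta=\varepsilon/\alpha^2$. We must show $\delta\le900\eta\alpha$. Since $\delta\le\alpha$, we may assume $\eta\le1/900$.

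**$A$ is close to a subcube.** Let $V\subseteq L^2(\mu\otimes\mu)$ be the space of functions of $x\wedge y$. Since $F(x\wedge y)/\alpha\in V$,
$$\operatorname{dist}(u_A\otimes u_A,V)^2\le\eta.$$
Every element of $V$ is invariant under each exchange $x_i\leftrightarrow y_i$. Therefore $\|\Pi(u_A\otimes u_A)\|^2\ge1-\eta$, and Lemma 6 gives $\omega(u_A)\ge1-2\eta$. Lemma 7 now gives a subcube
$$B=\{x:\ x_i=1\text{ for }i\in S,\ \ x_i=0\text{ for }i\in R\}$$
with $\langle u_A,u_B\rangle^2\ge1-108\eta$. By (2), $\mu(A\triangle B)\le123\eta\alpha$. In particular $\mu(B)\le1.14\alpha$.

**The negative literals can be dropped.** We have $1-\langle u_A\otimes u_A,u_B\otimes u_B\rangle^2\le216\eta$. So (1) gives
$$\operatorname{dist}(u_B\otimes u_B,V)^2\le(1+\sqrt{216})^2\eta\le247\eta.$$

The projection onto $V$ is conditional expectation given $x\wedge y$, which acts on each coordinate separately. For $i\notin R$, the $i$th factor of $u_B\otimes u_B$ is already a function of $x_i\wedge y_i$. For $i\in R$, the factor is $1_{x_i=y_i=0}/(1-p_i)$. Its projection is $1_{x_i\wedge y_i=0}/(1+p_i)$, which has squared norm $(1-p_i)/(1+p_i)$. Hence
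$$\tau:=\prod_{i\in R}(1-p_i)\ \ge\ \prod_{i\in R}\frac{1-p_i}{1+p_i}\ \ge\ 1-247\eta.$$

Let $Q_S=\mathrm{AND}_S^{-1}(1)\supseteq B$. Then
$$\mu(Q_S\setminus B)=\frac{1-\tau}{\tau}\mu(B)\le341\eta\cdot1.14\alpha\le389\eta\alpha.$$
So $\delta\le\mu(A\triangle Q_S)\le512\eta\alpha$. $\square$

## 3. Proof of Theorem 2

Implicit constants depend on $m$ and $\zeta$. If $\eta$ exceeds a fixed positive constant, then $h=0$ works. So assume $\eta$ is small, and relabel so that $p=p_1$ is the largest bias.

For each $j\ge2$, condition on $f_l(x^l)=1$ for all $l\ne1,j$, and fix the best values of those inputs. This gives a Boolean $F_j$ with
$$\Pr[F_j(x^1\wedge x^j)\ne f_1(x^1)f_j(x^j)]\le\eta\alpha_1\alpha_j.\tag{5}$$

**The function $f_1$.** Write $x^2=y\wedge w$ with independent $y\sim\mu_p$ and $w\sim\mu_{p_2/p}$. The set $B=\{y:f_2(y\wedge w)=1\}$ has expected measure $\alpha_2$. So we can fix $w$ such that $\beta=\mu_p(B)>0$ and the conditional error in (5), for $j=2$, is at most $\eta\alpha_1\beta$.

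Let $A=f_1^{-1}(1)$. Then $1_{A\times B}(x,y)$ is $\eta\alpha_1\beta$-close under $\mu_p\otimes\mu_p$ to a Boolean function of $x\wedge y$. By symmetry, $1_{B\times A}$ is equally close to the same function. Hence $\mu_p(A\cap B)^2\ge(1-\eta)\alpha_1\beta$, and (2) gives $\mu_p(A\triangle B)=O(\eta\alpha_1)$.

Thus $f_1(x)f_1(y)$ is $O(\eta\alpha_1^2)$-close to a Boolean function of $x\wedge y$. By Theorem 1, $f_1$ is $O(\eta\alpha_1)$-close to some $h\in\mathcal A$. Since $\eta$ is small, $h=\mathrm{AND}_S$ for some $S$ with $p^{|S|}\geq\alpha_1/2$.

**The other functions.** Fix $j\ge2$, and put $q=p_j$ and $Y=f_j^{-1}(1)$. For $x\sim\mu_p$ and $y\sim\mu_q$, (5) gives
$$\Pr[F_j(x\wedge y)\ne h(x)1_Y(y)]=O(\eta\,p^{|S|}\alpha_j).\tag{6}$$

For $y\in Y\setminus Q_S$, choose $i\in S$ with $y_i=0$. Then $F_j(x\wedge y)$ does not depend on $x_i$. So the error conditional on $y$ is at least $p^{|S|-1}\min(p,1-p)\ge\zeta p^{|S|}$. Therefore $\mu_q(Y\setminus Q_S)=O(\eta\alpha_j)$.

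Next condition on $x,y\in Q_S$, and put $b=\mu_q(Y\mid Q_S)$. Outside $S$, the squared correlation of $y_i$ and $x_iy_i$ is $p(1-q)/(1-pq)\le1-\zeta$. By (F1), every function of $x\wedge y$ has mean squared distance at least $\zeta b(1-b)$ from $1_Y(y)$. So (6) gives $q^{|S|}b(1-b)=O(\eta\alpha_j)$.

Since $q^{|S|}b=\mu_q(Y\cap Q_S)\ge\alpha_j/2$, we get $1-b=O(\eta)$, and so $b\ge1/2$. Hence $\mu_q(Q_S\setminus Y)=q^{|S|}(1-b)=O(\eta\alpha_j)$. This proves the claim for $f_j$.

**The function $F$.** Replacing the $f_j$ by $h$ one at a time changes their product with probability $O(\eta\prod_j\alpha_j)=O(\varepsilon)$. Since $\prod_jh(x^j)=h(z)$, the claim for $F$ follows. $\square$

## 4. Arbitrary gates, and the lower bounds

Write $z=\varphi(x^1,\dots,x^m)$. A *literal* is a function $x_i$ or $1-x_i$. Call $\varphi$ *special* if it is affine over $\mathbb F_2$ or is one of AND, NAND, OR, NOR. We use two known results.

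- **Classification** ([DH]; see [CFMMS, Section 2.1]). Every member of $\mathcal P_\varphi$ is affine, an AND, or an OR. If $\varphi$ is not special, every member is a constant or a literal.
- **Qualitative stability** ([CFMMS, Theorem 1.1], combined with the classification). Let $\varphi$ be non-special. For every $\delta_1>0$ there is $\varepsilon_1>0$ such that, in the setting of Theorem 3, $\varepsilon\le\varepsilon_1$ implies that $f$ is $\delta_1$-close to a constant or a literal.

The following lemma lets us use qualitative stability at just one fixed accuracy.

**Lemma 8.** There is $\delta_0=\delta_0(\varphi)>0$ with the following property. Let $b\in\{0,1\}^m$, let $K$ be a smallest set with $\varphi(b\oplus1_K)\ne\varphi(b)$, and suppose $k=|K|<m$. Let $g_1,\dots,g_m$ be Boolean with $\Pr[g_j\ne b_j]\le\delta\le\delta_0$ for all $j$, and $\Pr[g_j\ne b_j]=\delta$ for $j\in K$. Then every Boolean $F$ satisfies
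$$\Pr[F(z)\ne\varphi(g_1(x^1),\dots,g_m(x^m))]\ge\delta^k/4.$$

*Proof.* Define the events
$$E=\{\varphi(g_1(x^1),\dots,g_m(x^m))\ne\varphi(b)\},\qquad Z=\{F(z)\neq\varphi(b)\},$$
$$W=\{g_j(x^j)\ne b_j\text{ for all }j\in K\}.$$
Then $\Pr[W]=\delta^k$ and $\Pr[E]\le2^m\delta^k$. Also $\Pr[E\cap W]\ge(1-m\delta)\delta^k\ge\delta^k/2$. If the conclusion fails, then $\Pr[Z\cap W]\ge\delta^k/4$ and $\Pr[Z]\le2^{m+1}\delta^k$.

For uniform $a\in\{0,1\}^m$, put $\sigma^2=\operatorname{Var}(\mathbb E[\varphi(a)\mid a_K])/\operatorname{Var}\varphi(a)$. Since $\varphi$ depends on a variable outside $K$, we have $\sigma<1$. The functions $\mathbb E[\chi_U(z)\mid(x^j)_{j\in K}]$ are orthogonal and have norms $\sigma^{|U|}$. By Cauchy–Schwarz and (F2), for every $d\geq1$,
$$\Pr[Z\cap W]^2\le\Pr[W]\sum_U\sigma^{2|U|}\,\widehat{1_Z}(U)^2\le\delta^k\big(\Gamma^d\Pr[Z]^{3/2}+\sigma^{2d}\Pr[Z]\big).$$
Thus $1/16\le4^{m+1}(\Gamma^d\delta^{1/2}+\sigma^{2d})$. This is false if we choose $d$ large and then $\delta_0$ small. $\square$

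### The upper bound in Theorem 3

*Special gates.* If $\varphi$ is affine, we use the Fourier analysis of linearity testing [BCHKS]. With $f'=(-1)^f$, it gives
$$1-2\varepsilon\le\sum_U|\widehat{f'}(U)|^{m+1}\le\max_U|\widehat{f'}(U)|.$$
So $f$ is $\varepsilon$-close to an affine function, which lies in $\mathcal P_\varphi$.

If $\varphi$ is AND or NAND, then $\kappa=m$. Apply Theorem 2 with $F=f$ or $F=1-f$. For $\delta=\operatorname{dist}(f,\mathcal A)$ it gives $\delta^m\le\delta(\mathbb Ef)^{m-1}=O(\varepsilon)$. For OR and NOR, apply this to $1-f(\neg x)$.

Now let $\varphi$ be non-special, so that $k_0,k_1<m$. We may assume $\varepsilon$ is small. Then $f$ is at distance $\delta$ from a constant or a literal, where $\delta$ is below any prescribed constant depending on $\varphi$.

*Near a constant $b$.* Constants belong to $\mathcal P_\varphi$, and Lemma 8 gives $\varepsilon\ge\delta^{k_b}/4$. This suffices unless $\varphi$ is balanced and $k_b\ge2$. In that case $z$ is uniform, so $f(z)$ is at distance at least $\delta$ from both constants. But $\varphi(f(x^1),\dots,f(x^m))$ is $2^m\delta^2$-close to a constant. Hence $\varepsilon\ge\delta-2^m\delta^2\geq\delta/2$.

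*Near a literal $\ell(x_1)$.* For $a\in\{0,1\}^m$, write $\ell(a)=(\ell(a_1),\dots,\ell(a_m))$. Condition on $(x^1_1,\dots,x^m_1)=a$. Then $\varphi(f(x^1),\dots,f(x^m))=\varphi(\ell(a))$ with probability at least $1-2m\delta$, while the conditional law of $f(z)$ depends only on $\varphi(a)$. Since $\varepsilon$ and $\delta$ are small, $\varphi(\ell(a))$ must be a function of $\varphi(a)$. So the literal belongs to $\mathcal P_\varphi$.

Choose $t\in\{0,1\}$ maximizing $\delta'=\Pr[f(t,\cdot)\ne\ell(t)]$, so that $\delta\le\delta'\le2\delta$. Choose $a$ with $a_1=t$ such that flipping the first entry of $\ell(a)$ changes $\varphi$. Condition on this $a$, and apply Lemma 8 with $b=\ell(a)$, $K=\{1\}$ and $g_j=f(a_j,\cdot)$. This gives $\varepsilon\ge2^{-m}\delta/4$. $\square$

### Optimality of Theorems 1 and 3

Fix $0<\delta\le1/2$ and let $n\to\infty$. Let $X$ contain each point of the cube independently with probability $\delta$. By the classification, $|\mathcal P_\varphi|=2^{O(n)}$. For any given Boolean $h$, Hoeffding's inequality and a union bound show that with high probability $X$ has measure $\delta+o(1)$ and $h\oplus1_X$ is at distance at least $\delta-o(1)$ from $\mathcal P_\varphi$.

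If $\varphi$ is balanced, take $f=x_1\oplus1_X$. Then $\varepsilon\le(m+1)\delta+o(1)$.

Otherwise choose $b$ with $k_b=\kappa$. As in the examples of [FLMM], we treat the middle layers separately. Let $f=b\oplus1_X$ on inputs of weight $n/2\pm n^{2/3}$, and let $f=\varphi(b,\dots,b)$ elsewhere. With probability $1-o(1)$, all the $x^j$ lie in the middle layers and $z$ does not. An error then requires at least $\kappa$ of the $x^j$ to lie in $X$. So $\varepsilon\le\binom m\kappa\delta^\kappa+o(1)$. For the binary AND, $\varepsilon=\delta^2+o(1)$. $\square$

## 5. Proof of Theorem 4

From now on, implicit constants depend only on $\zeta$. The last step of the next lemma follows Friedgut's junta argument [Fr].

**Lemma 9.** Under the hypotheses of Theorem 4, there is a $[0,1]$-valued $G$ with
$$\Pr[G\ne g]=O(\eta),\qquad\sum_i\|D_iG\|^2=O(1),\qquad\sum_i\|\min(D_iG,0)\|^2=O(\eta).$$
Moreover, for every $N\ge1$ there is a set $J$ with $|J|\le N$ such that, for all $k\ge0$,
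$$\|g-E_Jg\|^2=O\big(\eta+\Gamma^kN^{-1/2}+\|g^{>k}\|^2\big).\tag{7}$$

*Proof.* Put $H=Tf$. Since $f\ge0$, we have $H(x^{i\to1})\ge(1-\rho)H(x^{i\to0})\ge\zeta H(x^{i\to0})$.

If $y_i=1$, then $D_iH(y)$ equals $\sqrt{\rho/(1-\rho)}$ times the $\rho$-biased Fourier coefficient of $z\mapsto f(y\wedge z)$ at $\{i\}$. Bessel's inequality gives $\sum_{i:y_i=1}D_iH(y)^2\le1/\zeta$ for every $y$. Hence, for every set $W$,
$$\sum_i\mathbb E\big[D_iH(x)^2\,1_W(x^{i\to1})\big]\le\frac{\mu_p(W)}{p\zeta}.\tag{8}$$

Let $G=\Phi(H)$, where $\Phi$ is $0$ below $\lambda/4$, is $1$ above $\lambda/2$, and is linear in between. Let $W=\{\zeta\lambda/4\le H\le\lambda\}$. By the hypotheses and Markov's inequality, $\Pr[G\ne g]$ and $\mu_p(W)$ are both $O(\eta)$. Since $\Phi$ is $4/\lambda$-Lipschitz, (8) applied to the whole cube gives $\sum_i\|D_iG\|^2=O(1)$.

Write $D_iG=a_i+b_i$, where $b_i(x)=D_iG(x)1_W(x^{i\to1})$. By (8), $\sum_i\|b_i\|^2=O(\eta)$. If $x^{i\to1}\notin W$, there are two cases.

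- If $H(x^{i\to1})<\zeta\lambda/4$, then $G$ vanishes at both ends of the edge.
- If $H(x^{i\to1})>\lambda$, then $G(x^{i\to1})=1$, and $D_iG(x)\ne0$ forces $D_iH(x)>\lambda/2$.

So $0\le a_i\le1$, which proves the bound on $\min(D_iG,0)$. Put $s_i=\Pr[a_i\ne0]$. The second case and (8) give $s:=\sum_is_i=O(1)$.

Take $J=\{i:s_i>s/N\}$, so that $|J|\le N$. By (F2),
$$\sum_{U\not\subseteq J,\ |U|\le k}\hat G(U)^2\le\sum_{i\notin J}\|(D_iG)^{\le k}\|^2\le2\sum_i\|b_i\|^2+2\Gamma^k\sum_{i\notin J}s_i^{3/2}=O(\eta+\Gamma^kN^{-1/2}).$$
Since $\|g-G\|^2=O(\eta)$, this gives (7). $\square$

Fei and Ferreira Pinto [FF] proved a directed Poincaré inequality for the uniform measure. We need the biased case. The proof uses their observation that the cross terms below are nonnegative.

**Lemma 10.** For every real-valued $G$ there is a monotone $M$ with $\|G-M\|^2\le\sum_i\|\min(D_iG,0)\|^2$.

*Proof.* Put $q=p(1-p)$. For a function $h$, let $r_i=\min(D_ih,0)$ and $\mathcal E(h)=q\sum_i\|r_i\|^2$. The functional $\mathcal E$ is continuously differentiable on $L^2(\mu_p)$, with gradient $2\sum_i(x_i-p)r_i$. For $i\ne j$,
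$$\langle(x_i-p)r_i,(x_j-p)r_j\rangle=q^2\,\mathbb E[D_jr_i\cdot D_ir_j]\ge0,$$
because each of $D_jr_i$ and $D_ir_j$ is zero or has the sign of $D_iD_jh$. Therefore $\|\nabla\mathcal E\|^2\ge4\mathcal E$, and so $\|\nabla\sqrt{\mathcal E}\|\ge1$ wherever $\mathcal E>0$.

Let $M$ minimize $\sqrt{\mathcal E(M)}+\frac12\|M-G\|$. If $\mathcal E(M)>0$, a small step against $\nabla\sqrt{\mathcal E}$ would decrease this quantity. So $\mathcal E(M)=0$, which means that $M$ is monotone. Comparing with the value at $G$ gives $\|M-G\|^2\le4\mathcal E(G)$, and $4q\le1$. $\square$

*Proof of Theorem 4.* By Lemma 9 and (F3), $\|g^{>k}\|^2=O(\eta+1/k)$. Take $k=\lceil1/\eta\rceil$ and $N=\Gamma^{2k}/\eta^2$ in (7). Then $\|g-E_Jg\|^2=O(\eta)$ and $|J|\le e^{O(1/\eta)}$.

Lemmas 9 and 10 give a monotone $M$ with $\|g-M\|^2=O(\eta)$. The function $E_JM$ is monotone, and
$$\|g-E_JM\|\le\|g-E_Jg\|+\|g-M\|=O(\sqrt\eta).$$
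The indicator of $\{E_JM\ge1/2\}$ is the required function. $\square$

## 6. Proof of Theorem 5

We may assume that $\eta$ is small in terms of $\zeta$. Call a Boolean function *admissible* if it is zero, or is an AND of at most $r$ clauses, where the clauses are ORs of disjoint nonempty sets of variables. If $\rho<1/2$, we also require the clauses to be singletons.

Theorems 2.3 and 2.6 of [FLMM] give a constant $r=r(\zeta)\ge1$ with the following property: for every accuracy, if $\|Tf-\lambda g\|_1$ is small enough in terms of that accuracy and $\zeta$, then $g$ is that close to an admissible function.

Put $d=(r+2)^2$ and take an accuracy below $\zeta^d$. We obtain $\eta_0(\zeta)>0$ such that, in dimension at most $d$, error at most $\eta_0$ forces $g$ to be admissible.

In dimension $n$, fixing the coordinates outside a set $I$ to $\beta$ turns $Tf$ into $Tf_\beta$, where $f_\beta=\mathbb E_zf(\cdot,\beta\wedge z)$. So Markov's inequality gives
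$$\Pr_\beta[g(\cdot,\beta)\text{ is not admissible}]\le\eta/\eta_0\qquad\text{whenever }|I|\le d.\tag{9}$$

### 6.1 From local to global structure

Call a point $x$ *good* for $h$ if $h$ is admissible on every subcube of dimension at most $d$ through $x$. Otherwise call it *bad*.

**Lemma 11.** Let $h$ be a Boolean function of at most $N$ variables, $N\geq 1$, whose bad points have measure $\theta$. Then $h$ is $O(N^3\theta^{1/(r+1)})$-close to an admissible function.

*Proof.* For a zero $w$ of $h$, put $S(w)=\{i:h(w\vee e_i)=1\}$. A nonempty set $S$ is *visible at $x$* if $S=S(w)$ for some zero $w=x\vee1_R$ with $|R|\le r$. This forces $x_S=0$. At most $(N+1)^r$ sets are visible at any point. We repeatedly use the following observation.

$(*)$ Suppose $h$ is admissible on a subcube with free coordinates $I$, that $w$ is a zero in this subcube, and that $i\in S(w)\cap I$. Then the clause containing $i$ is the only clause violated at $w$, and its variable set is $S(w)\cap I$.

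**(a)** *If zeros $w,w'$ lie within Hamming distance $r+1$ of a good point $x$, then $S(w)$ and $S(w')$ are equal or disjoint.*

Let $i$ lie in both sets, and let $l\in S(w)$. Apply $(*)$ in a subcube of dimension at most $2r+4$ that contains $x,w,w'$ and has $i,l$ free. It gives $l\in S(w')$. The reverse inclusion is symmetric.

**(b)** *At a good point the visible sets are pairwise disjoint, there are at most $r$ of them, and they are singletons if $\rho<1/2$.*

Disjointness follows from (a). Given $r+1$ visible sets, free their witnessing sets $R$ and one element of each visible set. This subcube has dimension at most $(r+1)^2$, and by $(*)$ it has $r+1$ distinct clauses, which is impossible. Similarly, two elements of one visible set give a clause that is not a singleton.

**(c)** *If $S$ is visible at a good point $x$ and $j\notin S$, then $S$ is visible at $x'=x\oplus e_j$.*

Let $w=x\vee1_R$ be a witness and let $i\in S$. Work in the subcube through $x$ with free coordinates $R\cup\{i,j\}$. The point $w\vee e_j\ge x'$ violates exactly the clause containing $i$. From each other clause, choose a coordinate at which $w\vee e_j$ equals $1$, and let $R'$ be the set of chosen coordinates. Then $|R'|\le r$, the point $w'=x'\vee1_{R'}$ is a zero, and $i\in S(w')$. By (a), $S(w')=S$.

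**(d)** *Let $X$ be the set of zeros at which no set is visible. If $x\in X$ and $x'=x\oplus e_j$ are both good, then $x'\in X$.*

We have $h(x\vee1_R)=0$ whenever $|R|\le r$. Otherwise, the point just before the first one of $h$ on an upward path from $x$ would witness a visible set. In particular $h(x\vee e_j)=0$, so $h(x')=0$ by monotonicity on this edge.

Suppose $S=S(x'\vee1_R)$ were visible at $x'$. By (c) we would have $j\in S$. Then $x=x'\vee e_j$ and $h(x\vee1_R)=1$, a contradiction.

**Constructing a CNF.** If every boundary edge of a set $Y$ meets a set $B$, then (F3) gives
$$\min\{\mu_p(Y),1-\mu_p(Y)\}\le2N\mu_p(B).\tag{10}$$
By (d), either $h$ is $2N\theta$-close to zero and we are done, or $\mu_p(X)\le2N\theta$. Assume the latter.

For nonempty $S$, let $Z_S=\{x:x_S=0\}$, and let $Y_S\subseteq Z_S$ be the set of points where $S$ is visible. By (c), and by (10) applied inside $Z_S$,
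$$\min\{\mu_p(Y_S),\mu_p(Z_S\setminus Y_S)\}\le2N\mu_p(\text{bad points of }Y_S).$$
The right sides sum over $S$ to at most $2N(N+1)^r\theta$.

Let $\mathcal S=\{S:\mu_p(Y_S)>\mu_p(Z_S)/2\}$. Outside an event of probability $\theta'=O(N^{r+1}\theta)$, the point $x$ is good, $x\notin X$, and the sets visible at $x$ are exactly those $S\in\mathcal S$ with $x_S=0$.

By local monotonicity, nothing is visible at a good point where $h=1$. So $h$ is $\theta'$-close to $\bigwedge_{S\in\mathcal S}\bigvee_{i\in S}x_i$. Moreover, except with probability $\theta'$, the violated clauses of this CNF satisfy the conclusions of (b).

**Pruning the CNF.** If $\rho<1/2$, first delete all clauses that are not singletons. This changes the function with probability at most $\theta'$.

For each ordered pair $i\ne j$, consider the family of clauses containing both $i$ and $j$, and the family of clauses containing $i$ but not $j$. Both families contain a violated clause with probability at most $\theta'$. By (F4), one of the two contains a violated clause with probability at most $\sqrt{\theta'}$. Delete that family.

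The remaining clauses are pairwise disjoint, so there are at most $N$ of them. Delete each clause that is violated with probability at most $\theta'^{1/(r+1)}$. At most $r$ clauses survive: by independence, $r+1$ survivors would be violated simultaneously with probability greater than $\theta'$.

The result is admissible, and its distance from $h$ is at most
$$2\theta'+N^2\sqrt{\theta'}+N\theta'^{1/(r+1)}=O(N^3\theta^{1/(r+1)}).\qquad\square$$

### 6.2 The structure of $g$

The hypothesis of Theorem 5 implies that of Theorem 4, with $\lambda/2$ in place of $\lambda$ and error $O(\eta)$. The squared correlation of $x_i$ and $x_iz_i$ is at most $\rho\le 1/2$, so (F1) gives $\|g^{>k}\|^2=O(\eta+2^{-k})$, as in [FLMM].

Apply (7) with
$$N=\eta^{-1/((d+4)(r+1))},\qquad k=\lfloor\tfrac14\log_\Gamma N\rfloor.$$
We obtain $J$ with $|J|\le N$ and $\|g-E_Jg\|^2\le\eta^{\Omega(1)}$.

For a random assignment $\beta$ outside $J$, put $g_\beta(x)=g(x_J,\beta)$. The expected distance between $g$ and $g_\beta$ is $2\|g-E_Jg\|^2$. By (9) and a union bound, the bad points of $g_\beta$ in $\{0,1\}^J$ have expected measure $O(N^d\eta)$. Fix $\beta$ for which both quantities are at most three times their expectations.

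By Lemma 11, $g_\beta$ is within $O(N^{d+3}\eta^{1/(r+1)})=O(1/N)$ of an admissible function $h$. Hence $\operatorname{dist}(g,h)\le\Delta:=\eta^{c_1}$ for some $c_1=c_1(\zeta)\in(0,1)$.

### 6.3 The structure of $f$

If $h=0$, then $\mathbb Eg\le\Delta$ and $\mathbb E_{\mu_{\rho p}}f=\mathbb E\,Tf\le2\Delta$, and we are done.

Otherwise put $\Lambda=(2/\zeta^2)^r$. Choose a constant $K\ge2$ with $\Lambda(1-\zeta)^K\le1/2$. Define $L_0$ by $\Lambda^{K^rL_0}=\Delta^{-1/2}$, so that $L_0=\Theta(\log(1/\eta))$.

Since $h$ has at most $r$ clauses, there is $L\in\{L_0,KL_0,\dots,K^rL_0\}$ such that no clause has size in $(L,KL]$. Let $h'$ be the AND of the clauses $S_1,\dots,S_s$ of size at most $L$, and let $I$ be their union. Then $|I|\le rL=O(\log(1/\eta))$, and
$$\operatorname{dist}(g,h')\le\Delta+r(1-\zeta)^{KL}=O(\eta^{\Omega(1)}).$$

On $\{0,1\}^I$ we have $T\tilde f=E_I(Tf)$. Every point of this cube has measure at least $\zeta^{|I|}$, so
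$$\|T\tilde f-\lambda h'\|_\infty\le\zeta^{-|I|}\big(2\Delta+r(1-\zeta)^{KL}\big).$$

In one dimension, $T^{-1}$ sends $(a_0,a_1)$ to $(a_0,(a_1-(1-\rho)a_0)/\rho)$. So on $\{0,1\}^I$ its $L^\infty$ operator norm is at most $(2/\zeta)^{|I|}$.

Finally, $T(\bigoplus_{i\in S}x_i)=\rho\bigvee_{i\in S}x_i$ whenever $\rho=1/2$ or $|S|=1$. Since the $S_t$ are disjoint, $T^{-1}h'=\rho^{-s}\bigwedge_t\bigoplus_{i\in S_t}x_i$. Therefore
$$\Big\|\tilde f-\lambda\rho^{-s}\bigwedge_t\bigoplus_{i\in S_t}x_i\Big\|_\infty\le\Lambda^L\big(2\Delta+r(1-\zeta)^{KL}\big)\le2\sqrt\Delta+r2^{-L_0}\le C\eta^c.\qquad\square$$

## References

- [AF] Y. Alekseev, Y. Filmus. Approximate polymorphisms of predicates. arXiv:2506.12155.
- [BCHKS] M. Bellare, D. Coppersmith, J. Håstad, M. Kiwi, M. Sudan. Linearity testing in characteristic two. *IEEE Trans. Inform. Theory* 42 (1996).
- [BJW] J. Beckey, F. G. Jeronimo, P. Wu. An optimal analysis of the product test. arXiv:2607.21477.
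- [CFMMS] G. Chase, Y. Filmus, D. Minzer, E. Mossel, N. Saurabh. Approximate polymorphisms. STOC 2022; arXiv:2106.00093.
- [DH] E. Dokow, R. Holzman. Aggregation of binary evaluations for truth-functional agendas. *Social Choice and Welfare* 32 (2009).
- [FF] Y. Fei, R. Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685.
- [FLMM] Y. Filmus, N. Lifshitz, D. Minzer, E. Mossel. AND testing and robust judgement aggregation. STOC 2020; arXiv:1911.00159. Numbering and quoted bounds follow the arXiv version.
- [Fr] E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica* 18 (1998).
- [HM] A. Harrow, A. Montanaro. Testing product states, quantum Merlin–Arthur games and tensor optimization. *J. ACM* 60 (2013).
- [N] I. Nehama. Approximately classic judgement aggregation. *Ann. Math. Artif. Intell.* 68 (2013).
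- [OD] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
- [PRS] M. Parnas, D. Ron, A. Samorodnitsky. Testing basic Boolean formulae. *SIAM J. Discrete Math.* 16 (2002).
- [SW] M. Soleimanifar, J. Wright. Testing matrix product states. SODA 2022.
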